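\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoremstar}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\AA}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\sL}{\mathscr{L}}
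\newcommand{\sO}{\mathscr{O}}
\newcommand{\sV}{\mathscr{V}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\orb}{\mathrm{orb}}
\newcommand{\git}{/\!\!/}
\newcommand{\Quot}{\mathfrak{Quot}}
\DeclareMathOperator{\DM}{DM}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\age}{age}

\title{On the Chow theory of GIT flops and gauged linear sigma models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Wang's conjecture, that $K$-equivalent varieties have isomorphic rational Chow motives, for wall-crossings of GIT quotients of a smooth variety. The reductive group, the wall and the dimension are arbitrary, and orbifolds are allowed. The isomorphism holds over the base of the wall-crossing, so it persists when a potential is added. As a consequence, the varieties in two geometric phases of a Calabi--Yau gauged linear sigma model have isomorphic Chow motives, and virtual flops preserve Chow groups with no condition on singularities or dimensions. We give applications to Orlov's conjecture for double mirrors, and to Quot schemes over path algebras.
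\end{abstract}

\maketitle

\section{Introduction}

Let a reductive group $G$ act on a smooth complex variety $U$ with a good quotient $U\to Z$. Each linearized line bundle determines a GIT quotient projective over $Z$, and two of them give a diagram
$$P_+\longrightarrow Z\longleftarrow P_-.$$
Every wall-crossing for a smooth projective $G$-variety has this form, with $U$ the semistable locus on the wall.

Wang conjectured that $K$-equivalent smooth projective varieties have isomorphic Chow motives \cite{Wa}. Known cases include ordinary flops \cite{LLW}, several types of stratified Mukai flops \cite{FW}, and simple $K$-equivalences, which were recently classified in \cite{RZ}. Jiang's Quot formula \cite{J} treats Grassmannian flops and flips, by lifting an identity in the Grothendieck ring of varieties to Chow groups. These proofs use the explicit geometry of the flop, which is not available for a general reductive group.

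Motivic integration applies to any $K$-equivalence, and shows that the cohomology groups agree, even integrally \cite{SS}. For Chow motives it only gives an equality in a completed Grothendieck group. To deduce an isomorphism one usually needs the motives to be finite-dimensional in Kimura's sense, which is unknown for a general quintic threefold. Our first result needs no such hypothesis. For a projective morphism $P\to Z$, denote by $h_Z(P)$ its relative Chow motive.

\begin{theoremstar}[Wall-crossing, see Thm.~\ref{thm:main} \& Cor.~\ref{cor:GIT}]
If the GIT quotients $P_\pm$ are smooth and $K$-equivalent, then
$$h_Z(P_+)\simeq h_Z(P_-).$$
In particular, if $Z$ is projective then Wang's conjecture holds for $P_+$ and $P_-$. If instead the two quotient stacks are $K$-equivalent orbifolds, the same holds for their orbifold motives.
\end{theoremstar}

The relative form of the statement allows us to go beyond birational geometry. Let $w\colon Z\to\AA^1$ be a function, called the \emph{potential}. When $U$ is a vector space and $G\subset SL(U)$, the triple $(U,G,w)$ is a Calabi--Yau gauged linear sigma model (see \cite{FJR}; we do not need an $R$-charge). The quotient stacks that are orbifolds are called its \emph{phases}, and they are all $K$-equivalent.

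\begin{theoremstar}[Virtual flops, see Thm.~\ref{thm:potential}]
Consider two $K$-equivalent phases and any potential $w$. Then the motives of vanishing cycles of $w$ in the two phases are isomorphic. Moreover:
\begin{enumerate}
\item Assume the phases are total spaces of vector bundles $\sV_\pm^\vee$ of ranks $r_\pm$ over varieties, and $w$ is given on them by sections of $\sV_\pm$ with zero loci $X_\pm$. Then for all $k$,
$$CH_{k-r_+}(X_+)\simeq CH_{k-r_-}(X_-).$$
The schemes $X_\pm$ may be singular and of excess dimension.
\item Assume the critical loci $X_\pm$ of $w$ are smooth connected projective varieties, along which $w$ vanishes and is Morse--Bott with oriented normal bundle of even rank. Then $h(X_+)\simeq h(X_-)$.
\end{enumerate}
\end{theoremstar}

Both theorems come from a lifting theorem, Thm.~\ref{thm:lift}, which answers in a general setting the question raised by \cite{J} of when an identity in the Grothendieck ring holds for Chow motives. It says that \emph{relative motives whose fibres have finite-dimensional Chow groups, over all fields, are determined by counting points on the fibres}. The fibres of a GIT morphism always have this property (Prop.~\ref{prop:GIT}), and $p$-adic integration supplies the point counts, as in Batyrev's theorem \cite{Ba}. The motives of $X_\pm$, about which little is known, appear only at the end, when a functor is applied to the relative isomorphism.

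Relative Chow motives are due to Corti--Hanamura \cite{CH}. The induction on supports in Thm.~\ref{thm:lift} is modelled on the uniqueness of parity sheaves \cite{JMW}, and Lem.~\ref{lem:alg} is a variant of the Rost nilpotence argument in \cite{VZ}.

\begin{remark}
We do not prove Wang's conjecture in general, since we need the flop to come from a smooth $U$, or at least to have fibres as above. Flips are treated only in the setting of \S\ref{sec:intro:quiver}. Our isomorphisms have rational coefficients and are not explicit, whereas those of \cite{J} are integral and explicit.
\end{remark}

\subsection{Applications to Calabi--Yau pairs}
The varieties $X_\pm$ in two phases of a Calabi--Yau model are expected to be derived equivalent; see \cite{BFK,HL} for the basic results. Orlov conjectured that derived equivalent varieties have isomorphic rational Chow motives \cite{Or}. The correspondence he proposed for this purpose can fail to be invertible \cite{MTY}. The second theorem proves the conclusion of Orlov's conjecture for the pairs in (2), for any gauge group. For example:

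\begin{theoremstar}[See Cor.~\ref{cor:BB}]
Batyrev--Borisov double mirrors have isomorphic orbifold Chow motives.
\end{theoremstar}

The closest earlier results known to us are the isomorphism of motives for Calabi--Yau pairs attached to roofs \cite[Thm.~C]{RZ}, and, in cohomology, the Landau--Ginzburg/Calabi--Yau isomorphism of state spaces \cite{CR}.

\subsection{Applications to Quot schemes over path algebras}\label{sec:intro:quiver}
Let $Q$ be a symmetric quiver with Euler form $\chi$. Let $\sG$ be a module over its path algebra with $a_i$ generators and $b_i\le a_i$ relations at the vertex $i$, and let $\sK$ be the transposed module. Put $\delta=a-b$, and let $N_e$ be the noncommutative Hilbert scheme of the opposite quiver with framing $\delta$ and dimension vector $e$.

\begin{theoremstar}[See Cor.~\ref{cor:quot}]
For every dimension vector $d$ there is an isomorphism of motives with compact support
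$$h_c(\Quot_d(\sG))\simeq\bigoplus_{0\le e\le d}h_c(\Quot_{d-e}(\sK))\otimes h_c(N_e)\otimes L^{\delta\cdot(d-e)-\chi(e,d-e)}.$$
\end{theoremstar}

This also holds in families. For the quiver with one vertex and no arrows, it is the Quot formula of \cite{J} with rational coefficients.

\subsection*{Convention}
Varieties are reduced and quasi-projective, possibly reducible, and defined over $\CC$ unless another field is named. Chow groups and motives have {\bf rational} coefficients. We use the {\bf contravariant} convention: $L=\one(-1)[-2]$ is the Lefschetz motive, and $h(\PP^1)=\one\oplus L$. We write $ML^j$ for $M\otimes L^j$, and call it a twist of $M$. Reductive groups may be disconnected.

\section{Preliminaries}

\subsection{Motives over a base}\label{sec:DM}
Standard references are \cite{Ay1,CD}. Let $\DM(S)$ be the category of constructible motives over $S$. It has the six operations, localization triangles and \'etale descent. It satisfies continuity: an object or morphism over a generic point spreads out to an open subset, uniquely after shrinking, and one over a field descends in the same way to a finitely generated subfield. An object with zero geometric stalks is zero. Morphisms over a field $K$ are the Galois invariant morphisms over $\overline K$. If $q\colon V\to V/\Gamma$ is the quotient by a finite group, then $\one=(q_*\one)^\Gamma$.

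For a variety $a\colon T\to\Spec K$, put $h_c(T)=a_!\one$ and $D_T=a^!\one$. We write $h(T)$ for $h_c(T)$ if $T$ is projective. Then
\begin{equation}\label{eq:chow}
\Hom(h_c(T),L^j)=\Hom(\one,D_TL^j)=CH_j(T),\qquad \Hom(\one,D_TL^j[1])=0.
\end{equation}
Chow motives over $K$ form a full subcategory of $\DM(K)$. For a projective morphism $f\colon P\to Z$, put $h_Z(P)=f_*\one$.

\begin{lemma}\label{lem:hom}
Let $P,P'$ be projective over $Z$, where $P$ has quotient singularities and pure dimension $n$. Then $D_P\simeq L^{-n}$, and
$$\Hom(h_Z(P'),h_Z(P)L^j)=CH_{n+j}(P'\times_ZP),\qquad \Hom(h_Z(P'),h_Z(P)L^j[1])=0.$$
In particular, a morphism $h_Z(P')\to h_Z(P)L^j$ defined over an open subset of $Z$ extends to $Z$.
\end{lemma}

\begin{proof}
The fundamental class is a morphism $\one\to D_PL^n$. On an \'etale chart $V/\Gamma$ with $V$ smooth, it is up to a nonzero scalar the invariant part of the corresponding isomorphism on $V$. So it is an isomorphism. The formulae follow from adjunction, proper base change and \eqref{eq:chow}. Finally, restriction of Chow groups to an open subset is surjective.
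\end{proof}

\begin{definition}
Two objects of $\DM(K)$ \emph{have the same character} if they have models over a finitely generated subfield $K_0\subset K$ whose $\ell$-adic realizations \cite{Ay3} have the same virtual character on $\Gal(\overline{K_0}/K_0)$. Two objects of $\DM(Z)$ have the same character if their stalks at every scheme-theoretic point of $Z$ do.
\end{definition}

The condition persists when $K_0$ is enlarged. By continuity, it is therefore preserved when isomorphic direct summands are removed from the two objects.

\subsection{Orbifolds and $K$-equivalence}
An \emph{orbifold} $\cP$ is a connected smooth separated Deligne--Mumford stack with trivial generic stabilizer and quasi-projective coarse space $P$. Its \emph{sectors} $P_\alpha$ are the coarse spaces of the connected components of its inertia stack. They have quotient singularities and are finite over $P$. If the automorphism attached to $\alpha$ acts on a vector bundle $\sV$ with eigenvalues $e^{2\pi i t_k}$, $0\le t_k<1$, put $\age_\alpha(\sV)=\sum t_k$. Write $\age(\alpha)=\age_\alpha(T_\cP)$. When $P$ is projective over $Z$, define
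$$h_Z^{\orb}(\cP)=\bigoplus_\alpha h_Z(P_\alpha)L^{\age(\alpha)}.$$
Fractional exponents are a notation for a grading. The right side stands for the family, indexed by $c\in\QQ\cap[0,1)$, of the objects $\bigoplus_{\age(\alpha)\in c+\ZZ}h_Z(P_\alpha)L^{\age(\alpha)-c}$. All statements are meant for each $c$.

A rational $n$-form on an $n$-dimensional orbifold has a divisor on $\cP$, which descends to a $\QQ$-Cartier $\QQ$-divisor on $P$. A birational map $\cP_+\dashrightarrow\cP_-$ is a \emph{$K$-equivalence} if the two divisors of one such form have the same pullback to a common resolution of $P_+$ and $P_-$.

We recall the orbifold formula of $p$-adic integration; see \cite{Ya} and \cite[\S2]{GWZ}. Let $\cP$ be a smooth family of $n$-dimensional orbifolds over $\ZZ_p$ whose stabilizers have orders dividing $p-1$. Consider the $\ZZ_p$-points of $P$ whose generic point lies in a fixed dense open subscheme of $\cP$. They carry the measure $|\eta|^{1/m}$, where $\eta$ is a local generator of a suitable power $\omega_\cP^{\otimes m}$. The points reducing into a subset $A\subset P(\FF_p)$ have total volume
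\begin{equation}\label{eq:vol}
p^{-n}\sum_\alpha p^{\age(\alpha)}\cdot\#\{x\in P_\alpha(\FF_p)\text{ lying over }A\}.
\end{equation}

\begin{proposition}\label{prop:count}
Let $\cP_\pm$ be orbifolds projective over $Z$ and $K$-equivalent over $Z$. Then $h_Z^{\orb}(\cP_+)$ and $h_Z^{\orb}(\cP_-)$ have the same character.
\end{proposition}

\begin{proof}
Let $z\in Z$ have residue field $K$. Extend scalars to $K$, so that $z$ becomes a rational point, and let $F_{\pm,\alpha}$ be the fibres of the sectors over $z$. Let $Y$ be a common resolution of $P_\pm$, and $V$ a dense open subscheme common to $Y$ and $\cP_\pm$. Spread these data and the $K$-equivalence out over a finitely generated subring $R\subset K$. We may assume that $R$ is smooth over $\ZZ$, that $V$ is fibrewise dense, and that the $\ell$-adic cohomology sheaves of the $F_{\pm,\alpha}$ are lisse. We may also assume that $R$ contains $1/(N\ell)$ and the $N$-th roots of unity, where $N$ is divisible by the orders of all stabilizers.

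Any homomorphism $R\to\FF_p$ lifts to $\ZZ_p$. After this base change, let $\Omega\subset V(\QQ_p)$ consist of the points whose image in $Z$ extends to a $\ZZ_p$-point congruent to $z$. By properness, they extend to $\ZZ_p$-points of $Y$ and of $P_\pm$. Local generators of $\omega_{\cP_+}^{\otimes m}$ and $\omega_{\cP_-}^{\otimes m}$ differ by a unit on $Y$, so the two measures on $\Omega$ agree. By \eqref{eq:vol},
$$\sum_\alpha p^{\age(\alpha)}\#F_{+,\alpha}(\FF_p)=\sum_\alpha p^{\age(\alpha)}\#F_{-,\alpha}(\FF_p).$$
The numbers $p^c$, $c\in\QQ\cap[0,1)$, are linearly independent over $\QQ$. So the equality holds separately for each class of ages modulo $\ZZ$. By the trace formula, the two virtual characters agree on the Frobenius elements of the closed points of $\Spec R$ with prime residue field. These points have density one, and Chebotarev's theorem \cite[Ch.~9]{Se} finishes the proof.
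\end{proof}

\subsection{GIT quotients}\label{sec:GIT}
Let $U$ be a smooth connected variety with an action of a reductive group $G$ and a good quotient $\pi\colon U\to Z$. For a linearized line bundle $\sL$, the \emph{GIT quotient} is
$$P=U^{ss}(\sL)\git G=\Proj_Z\bigoplus_{m\ge0}(\pi_*\sL^m)^G.$$
If $\cP=[U^{ss}(\sL)/G]$ is an orbifold, we call it a \emph{phase}. Any two phases are open in $[U/G]$, hence birational over $Z$. They are $K$-equivalent if a positive power of $\omega_{[U/G]}$ is pulled back from $Z$. This holds when $U$ is a vector space and $G\subset SL(U)$.

We use three theorems of Luna \cite{Lu1,Lu2}. Let $Y$ be a variety with an action of a reductive group $H$ and a good quotient, over an algebraically closed field of characteristic zero.
\begin{enumerate}
\item[(L1)] The stabilizer $R$ of a point with closed orbit is reductive. All stabilizers in a saturated neighbourhood of that orbit are conjugate to subgroups of $R$. The classes of the groups $R$ stratify $Y\git H$. If the action is free, $Y\to Y\git H$ is a principal bundle.
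\item[(L2)] If $Y$ is smooth, each reduced fibre of $Y\to Y\git H$ has the form $H\times^R\cN$, where $R$ is reductive and $\cN$ is the nullcone of a representation of $R$.
\item[(L3)] If $R\subset H$ is reductive, then so is its normalizer $N_H(R)$, and $Y^R\git N_H(R)\to Y\git H$ is finite.
\end{enumerate}

\section{Chow-finite fibres and the lifting theorem}

\subsection{Chow-finite fibres}

\begin{definition}
A variety $F$ over an algebraically closed field $K$ is \emph{Chow-finite} if there are finitely many cycles on $F$ which span $CH_*(F_{K'})$ for every field extension $K'/K$. A morphism is Chow-finite if all its reduced geometric fibres are.
\end{definition}

\begin{lemma}\label{lem:CF}
Open subsets and proper surjective images of Chow-finite varieties are Chow-finite, and so is a variety stratified by Chow-finite varieties. If $F$ is Chow-finite, then $CH_*(F)\otimes CH_*(T)\to CH_*(F\times T)$ is surjective for every variety $T$.
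\end{lemma}

\begin{proof}
The first sentence follows from the localization sequence, and from the surjectivity of pushforward along a proper surjection with rational coefficients. For the second, restrict a cycle to the fibre over a generic point of $T$. After subtracting exterior products, the cycle comes from $F\times T'$ with $T'\subsetneq T$ closed. Now use Noetherian induction.
\end{proof}

\begin{lemma}\label{lem:null}
Let $\cN$ be the nullcone of a representation $V$ of a reductive group $H$. If an invariant open subset $Y\subset\cN$ has a good quotient variety $F$, then $F$ is Chow-finite.
\end{lemma}

\begin{proof}
Assume first that $Y\to F$ is a principal bundle. Let $B$ be a Borel subgroup of the identity component of $H$. For a dominant cocharacter $\lambda$, the sum $V_\lambda\subset V$ of its positive weight spaces is $B$-stable. There are finitely many such subspaces, and $\cN=\bigcup_\lambda H\cdot V_\lambda$ by the Hilbert--Mumford criterion. Hence the closed subvarieties $(Y\cap V_\lambda)/B$ of the flag bundle $Y/B\to F$ are proper over $F$ and cover it. Over any field extension, their Chow groups are the $B$-equivariant Chow groups of an open subset of a vector space. These are spanned by monomials of bounded degree in the first Chern classes of a basis of characters of $B$ \cite{EG}. So $F$ is Chow-finite by Lem.~\ref{lem:CF}.

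In general, it suffices to treat the stratum $F_R\subset F$ of closed orbits with stabilizer conjugate to $R$. By (L1) there is an open set $F'\supset F_R$ over which all stabilizers are conjugate to subgroups of $R$. Let $Y'\subset Y^R$ be the preimage of $F'$. A point of $Y'$ has stabilizer exactly $R$. Its orbit has the least dimension occurring over $F'$, so it is closed. Thus $H'=N_H(R)/R$ acts freely on $Y'$, and by (L3) the map $Y'/H'\to F'$ is finite with image $F_R$.

By (L3) again, $V^R\git H'\to V\git H$ is a finite map of cones, so only the vertex maps to the vertex. Therefore $\cN\cap V^R$ is the nullcone of $H'$ in $V^R$, and $Y'$ is open in it. The first case shows that $Y'/H'$ is Chow-finite, hence so is $F_R$.
\end{proof}

\begin{proposition}\label{prop:GIT}
In the situation of \S\ref{sec:GIT}, every GIT quotient is Chow-finite over $Z$, and so is every sector of a phase.
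\end{proposition}

\begin{proof}
More generally, let $U^\circ\subset U$ be an invariant open subset with a good quotient variety. Good quotients commute with base change in characteristic zero. By (L2), a reduced geometric fibre of $U^\circ\git G\to Z$ is therefore the good quotient of an open subset of a nullcone. It is Chow-finite by Lem.~\ref{lem:null}.

The sectors of a phase are the components of the varieties $(U^{ss})^g\git C_G(g)$, for finitely many $g\in G$ of finite order. The variety $U^g$ is smooth and $C_G(g)$ is reductive. By the first paragraph, the sectors are Chow-finite over $U^g\git C_G(g)$. This is finite over $Z$ by (L3), since $C_G(g)$ has finite index in the normalizer of $\langle g\rangle$.
\end{proof}

\subsection{The lifting theorem}
Let $\cT(Z)\subset\DM(Z)$ consist of the direct summands of finite sums
\begin{equation}\label{eq:sum}
\bigoplus_k h_Z(P_k)L^{j_k},
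\end{equation}
where each $P_k$ is connected, has quotient singularities, and is projective and Chow-finite over $Z$.

\begin{theorem}[Lifting theorem]\label{thm:lift}
Two objects of $\cT(Z)$ with the same character are isomorphic.
\end{theorem}

In particular, consider an identity in $K_0(Var_Z)[\mathbb L^{-1}]$ between two sums $\sum[P_k]\mathbb L^{j_k}$ of this kind. It gives equal characters, so it lifts to an isomorphism of relative Chow motives. We first show:

\begin{lemma}\label{lem:alg}
Every endomorphism $u$ of an object $M\in\cT(Z)$ is killed by a nonzero polynomial in $\QQ[t]$.
\end{lemma}

\begin{proof}
Write $M$ as a summand of \eqref{eq:sum}. For a variety $g\colon T\to Z$, consider the right $\End(M)$-module
$$E(T)=\bigoplus_j\Hom(g^*M,D_TL^j).$$
We claim that every $x\in E(T)$ is killed by a nonzero polynomial in $u$, and argue by Noetherian induction on $T$. Let $\tau$ be a generic point of $T$. Near $\tau$ the object $D_T$ is a power of $L$. By continuity, the colimit of $E(T^\circ)$ over the neighbourhoods $T^\circ$ of $\tau$ is $\bigoplus_j\Hom(M_\tau,L^j)$. By \eqref{eq:chow}, this is a summand of $\bigoplus_kCH_*(P_k\times_Z\tau)$. The latter embeds in the Chow groups of the geometric fibres, so it is finite-dimensional.

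Hence there is a polynomial $p\ne0$ such that $x\cdot p(u)$ vanishes on some $T^\circ$. The localization sequence
$$E(T\setminus T^\circ)\to E(T)\to E(T^\circ)$$
is exact and $\End(M)$-linear, so the claim follows from the induction hypothesis.

Let $\iota$ be the inclusion of $M$ in \eqref{eq:sum}. By adjunction and Lem.~\ref{lem:hom}, its $k$-th component is an element of $E(P_k)$. So $\iota\circ p(u)=0$ for some $p\neq0$, and then $p(u)=0$.
\end{proof}

\begin{lemma}\label{lem:generic}
Let $M,N\in\cT(Z)$ vanish outside a closed subset $i\colon S\hookrightarrow Z$, and let $\eta$ be a generic point of $S$.
\begin{enumerate}
\item The geometric stalk $M_{\bar\eta}$ is a finite sum of powers of $L$.
\item If $M_\eta$ and $N_\eta$ have the same character, then they are isomorphic.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $M$ as a summand of \eqref{eq:sum}, and let $F_k$ be the fibre of $P_k$ over $\bar\eta$. By base change, $(i^*M)_{\bar\eta}$ is a summand of a sum of twists of the $h(F_k)$. Since $D_{P_k}$ is a power of $L$, and so is $D_S$ near $\eta$, base change also shows that $(i^!M)_{\bar\eta}$ is a summand of a sum of twists of the duals $h(F_l)^\vee$.

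As $M$ is supported on $S$, we have $i^!M\simeq i^*M$. So the identity of $M_{\bar\eta}$ factors through a matrix of morphisms $h(F_k)L^a\to h(F_l)^\vee L^b$. By \eqref{eq:chow}, each entry is a class in $CH_{b-a}(F_k\times F_l)$, and by Lem.~\ref{lem:CF} it is a sum of exterior products. An exterior product factors through a power of $L$. Thus $M_{\bar\eta}$ is a summand of a finite sum of powers of $L$. It is itself such a sum, because $\Hom(L^a,L^b)$ is $\QQ$ for $a=b$ and zero otherwise.

(2) By (1), $M_{\bar\eta}=\bigoplus_jA_j\otimes L^j$ and $N_{\bar\eta}=\bigoplus_jB_j\otimes L^j$. Here $A_j=\Hom(L^j,M_{\bar\eta})$ and $B_j=\Hom(L^j,N_{\bar\eta})$ are rational Galois representations with finite image. The same description holds for models over a large enough finitely generated field $K_0$, whose realizations are $\bigoplus A_j\otimes\QQ_\ell(-j)[-2j]$ and $\bigoplus B_j\otimes\QQ_\ell(-j)[-2j]$. The cyclotomic character of $K_0$ has infinite order, so terms with different $j$ have no common constituent. Hence $A_j$ and $B_j$ have the same character, and $A_j\simeq B_j$ over $\QQ$. The resulting isomorphism $M_{\bar\eta}\simeq N_{\bar\eta}$ and its inverse are Galois invariant, so they descend to $\eta$.
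\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:lift}]
Let $M,N\in\cT(Z)$ have the same character and vanish outside a closed subset $S$. We use Noetherian induction on $S$, the empty case being trivial. Let $\eta$ be a generic point of $S$. By Lem.~\ref{lem:generic} there are inverse isomorphisms between $M_\eta$ and $N_\eta$. As $M$ and $N$ are supported on $S$, these spread out to a neighbourhood of $\eta$ in $Z$. By Lem.~\ref{lem:hom} they extend to morphisms
$$a\colon M\to N,\qquad b\colon N\to M.$$

By Lem.~\ref{lem:alg}, both $ba$ and $ab$ are killed by a polynomial $t^mq(t)$ with $q(0)\ne0$. Choose $e\in\QQ[t]$ with $e\equiv0$ modulo $t^m$ and $e\equiv1$ modulo $q$. Then $e(ba)$ and $e(ab)$ are idempotents, intertwined by $a$ and $b$. Let
$$M=M'\oplus M'',\qquad N=N'\oplus N''$$
be the decompositions into their images and kernels. On $M'$ and $N'$ the maps $ba$ and $ab$ are invertible, so $a$ restricts to an isomorphism $M'\simeq N'$. On $M''$ and $N''$ they are nilpotent, and they are the identity at $\eta$, so $M''_\eta=N''_\eta=0$. By continuity, $M''$ and $N''$ vanish outside a proper closed subset of $S$. They have the same character, so they are isomorphic by induction.
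\end{proof}

\section{Main results}

Throughout this section, $\cP_\pm$ are orbifolds projective over a variety $Z$ such that:
\begin{equation}\label{eq:hyp}
\text{$\cP_\pm$ are $K$-equivalent over $Z$, and all their sectors are Chow-finite over $Z$.}
\end{equation}

\begin{theorem}\label{thm:main}
Under \eqref{eq:hyp}, there is an isomorphism $h_Z^{\orb}(\cP_+)\simeq h_Z^{\orb}(\cP_-)$.
\end{theorem}

\begin{proof}
The graded pieces of both sides lie in $\cT(Z)$, and have the same character by Prop.~\ref{prop:count}. Apply Thm.~\ref{thm:lift}.
\end{proof}

\begin{corollary}\label{cor:GIT}
In the situation of \S\ref{sec:GIT}, condition \eqref{eq:hyp} holds for any two $K$-equivalent phases. It also holds for any two GIT quotients $P_\pm$ which are smooth varieties and $K$-equivalent over $Z$, even if there are strictly semistable points. In the latter case $CH_k(P_+\times_ZT)\simeq CH_k(P_-\times_ZT)$ for every $Z$-variety $T$, and $h(P_+)\simeq h(P_-)$ if $Z$ is projective.
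\end{corollary}

\begin{proof}
Condition \eqref{eq:hyp} follows from Prop.~\ref{prop:GIT}. For the rest, pull the isomorphism of Thm.~\ref{thm:main} back to $T$, push it to a point with compact support, and use \eqref{eq:chow}.
\end{proof}

\subsection{Adding a potential}
Let $w\colon Z\to\AA^1$ be a function with zero fibre $Z_0$; we also write $w$ for its pullbacks. Let $\Psi_w$ be Ayoub's nearby cycle functor \cite[Ch.~3]{Ay1}. Define the vanishing cycles by the triangle
$$\Phi_wM\to M|_{Z_0}\to\Psi_wM.$$
These functors commute with twists, smooth pullback and projective pushforward, and with Betti realization \cite{Ay2}. We have $\Phi_w\one=0$ where $w$ is smooth. See also \cite[App.~A]{HP}. The \emph{motive of vanishing cycles} of $(\cP,w)$ is
$$h(\cP,w)=(Z_0\to\Spec\CC)_!\,\Phi_w\,h_Z^{\orb}(\cP).$$
We single out two kinds of pairs $(\cP,w)$.
\begin{itemize}
\item The pair is of \emph{Cayley type} of rank $r$ if $\cP$ is the total space of $\sV^\vee$, for a vector bundle $\sV$ of rank $r$ on an orbifold $\cA$, and $w$ is the pairing with a section $s$ of $\sV$. Let $\cX\subset\cA$ be the zero locus of $s$, and $X_\alpha$ the zero locus in the sector $A_\alpha$. Put
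$$h_c^{\orb}(\cX)=\bigoplus_\alpha h_c(X_\alpha)L^{\age_\alpha(T_\cA)-\age_\alpha(\sV)}.$$
This is $h_c(\cX)$ if $\cX$ is a scheme, and the usual orbifold motive if $s$ is transverse.
\item The pair is of \emph{Morse--Bott type} of rank $r$ if the critical points of $w$ in its zero fibre have trivial stabilizers and form a smooth connected projective variety $X$ of codimension $2r$, and the Hessian of $w$ on the normal bundle is nondegenerate and oriented. Oriented means that its discriminant double cover is trivial. This is automatic if $X$ is simply connected, or if the normal bundle has a Lagrangian subbundle.
\end{itemize}

\begin{theorem}[Virtual flops]\label{thm:potential}
Assume \eqref{eq:hyp}. For any $w$ we have $h(\cP_+,w)\simeq h(\cP_-,w)$. Moreover:
\begin{enumerate}
\item If both pairs are of Cayley type, of ranks $r_\pm$, then $h_c^{\orb}(\cX_+)L^{r_+}\simeq h_c^{\orb}(\cX_-)L^{r_-}$. If the $\cX_\pm$ are schemes, then $CH_{k-r_+}(\cX_+)\simeq CH_{k-r_-}(\cX_-)$ for all $k$.
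\item If both pairs are of Morse--Bott type, then $h(X_+)\simeq h(X_-)$.
\end{enumerate}
\end{theorem}

\subsection{Proof of Theorem \ref{thm:potential}}
The next lemma is a motivic form of dimensional reduction \cite{Da}. It uses the kernel of Laumon's homogeneous Fourier transform \cite{La}. Let $j\colon\AA^1\setminus\{1\}\hookrightarrow\AA^1$ and $\sE=j_*\one$, and define an additive functor
$$\mathrm F_w(M)=(Z\to\Spec\CC)_!\,(M\otimes w^*\sE).$$

\begin{lemma}\label{lem:cayley}
If $(\cP,w)$ is of Cayley type of rank $r$, then $\mathrm F_w(h_Z^{\orb}(\cP))\simeq h_c^{\orb}(\cX)L^r$.
\end{lemma}

\begin{proof}
The stalk of $\sE$ at $0$ is $\one$. Its pushforward with compact support to a point vanishes, being the cone of the Gysin isomorphism $L\to h_c(\AA^1)$ of the point $1$.

The sectors of $\cP$ correspond to those of $\cA$. Namely, $P_\alpha$ is the coarse space of the invariant part of $\sV^\vee$, of rank $r_\alpha$ say, over the component $\alpha$ of the inertia stack of $\cA$. A geometric fibre of $q\colon P_\alpha\to A_\alpha$ is the quotient of a vector space by a finite group. On that vector space $w$ is a linear form, which vanishes exactly over $X_\alpha$. Hence $q_!w^*\sE$ is zero outside $X_\alpha$, and restricts to $q_!\one$ on $X_\alpha$.

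By Lem.~\ref{lem:hom} we have $q^!\one\simeq L^{-r_\alpha}$. The resulting trace map $q_!\one\to L^{r_\alpha}$ is an isomorphism on geometric stalks, hence an isomorphism. By the projection formula,
$$\mathrm F_w(h_Z(P_\alpha))\simeq h_c(X_\alpha)L^{r_\alpha}.$$
Finally, $P_\alpha$ has age $\age_\alpha(T_\cA)+\age_\alpha(\sV^\vee)$, and $r_\alpha+\age_\alpha(\sV^\vee)=r-\age_\alpha(\sV)$.
\end{proof}

\begin{lemma}\label{lem:morse}
If $(\cP,w)$ is of Morse--Bott type of rank $r$, then $h(\cP,w)\simeq h(X)L^r$.
\end{lemma}

\begin{proof}
We compute $\Phi_w\one$ on each sector. A sector is \'etale locally a finite quotient of a fixed locus $V^g$, where $V$ is a smooth chart of $\cP$. Since $w$ is $g$-invariant, a critical point of $w|_{V^g}$ is a critical point of $w$. So $\Phi_w\one$ vanishes on all twisted sectors, and on $P$ it is supported on $X$. The case $r=0$ is clear; assume $r>0$.

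Consider first $w=\sum_{i=1}^rx_iy_i$ on $\AA^{2r}$. Compactify it to the family of quadrics $Q_t=\{\sum x_iy_i=tv^2\}\subset\PP^{2r}$, which adds no critical point. Over $t\ne0$, the powers of the hyperplane class identify the relative motive with $\bigoplus_{i=0}^{2r-1}L^i$. So the specialization map from $h(Q_0)$ to the nearby motive is a split surjection onto this sum. The cone $Q_0$ is cellular, with $h(Q_0)\simeq\bigoplus_{i=0}^{2r-1}L^i\oplus L^r$. Hence $\Phi_w\one$ is $L^r$, placed at the origin.

In general, the Morse--Bott lemma and smooth base change show that $\Phi_w\one$ is isomorphic to $L^r$ \'etale locally on $X$. The sheaf of automorphisms of $L^r$ is the constant sheaf $\QQ^\times$, and $L^r$ has no negative self-extensions. By \'etale descent, $\Phi_w\one$ is the twist of $L^r$ by a character $\pi_1(X)\to\{\pm1\}$. Betti realization identifies this with the orientation character of the Hessian, which is trivial.
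\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:potential}]
Applying $\Phi_w$ to Thm.~\ref{thm:main} and pushing forward gives the first assertion. Applying $\mathrm F_w$ gives (1), by Lem.~\ref{lem:cayley} and \eqref{eq:chow}. In case (2), Lem.~\ref{lem:morse} gives $h(X_+)L^{r_+}\simeq h(X_-)L^{r_-}$. The lowest cohomology of the two sides lies in degrees $2r_+$ and $2r_-$, so $r_+=r_-$.
\end{proof}

\section{Applications}

\subsection{Calabi--Yau pairs}
By Cor.~\ref{cor:GIT}, Thm.~\ref{thm:potential} applies to any two phases of any reductive subgroup $G\subset SL(U)$, with any invariant polynomial $w$. We spell out the toric case.

Fix a reflexive Gorenstein cone of index $r$ and a Laurent polynomial $w$ supported on its lattice points of height one. In the construction of Batyrev--Borisov, a complete splitting of the dual cone and a compatible regular triangulation give a complete intersection of $r$ hypersurfaces in a projective toric orbifold. Two such complete intersections $\cX_\pm$ for the same $w$ are called \emph{double mirrors}. Favero and Kelly \cite{FK} realize the total spaces of the duals of the two defining bundles as phases of one diagonalizable subgroup of a special linear group, with $w$ as the common potential. They deduce that $\cX_+$ and $\cX_-$ are derived equivalent. Both pairs are of Cayley type of rank $r$, so Thm.~\ref{thm:potential} gives:

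\begin{corollary}\label{cor:BB}
For every $w$, the double mirrors satisfy $h_c^{\orb}(\cX_+)\simeq h_c^{\orb}(\cX_-)$. If they are smooth varieties, then their Chow motives are isomorphic, so Orlov's conjecture holds for them.
\end{corollary}

\subsection{Quot schemes over path algebras}
Let $Q$ be a finite quiver with as many arrows $i\to j$ as $j\to i$, and let
$$\chi(d,e)=\sum_id_ie_i-\sum_{i\to j}d_ie_j.$$
Let $S$ be a smooth connected variety. For each vertex $i$, let $A_i,B_i$ be vector bundles on $S$ of ranks $a_i\ge b_i$, and put $\delta=a-b$. Let $U\to S$ be the vector bundle parametrizing representations of $Q$ on the spaces $V_i=\CC^{d_i}$, together with maps
$$\alpha_i\colon A_i\to V_i,\qquad\beta_i\colon V_i\to B_i.$$
Put $G=\prod GL(V_i)$ and $Z=U\git G$. Let $M^+_d(A,B)$ be the quotient of the locus where the image of $\alpha$ generates $V$. Let $M_d^-(A,B)$ be the quotient of the locus where $\beta$ kills no nonzero subrepresentation. These are GIT quotients by free actions \cite{Ki}. Write $N_e=M_e^-(0,\CC^\delta)$, formed over a point. Direct sum gives a morphism $M^-_{d-e}(A,B)\times N_e\to Z$.

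\begin{theorem}\label{thm:flip}
There is an isomorphism
$$h_Z(M_d^+(A,B))\simeq\bigoplus_{0\le e\le d}h_Z\big(M^-_{d-e}(A,B)\times N_e\big)L^{\,b\cdot e-\chi(e,d-e)}.$$
\end{theorem}

\begin{proof}
We turn the flip into a flop. Replace $B_i$ by $B_i\oplus\sO_S^{\delta_i}$, and denote the resulting spaces by $\widehat U,\widehat Z,\widehat M^\pm$, and the new maps by $\gamma_i\colon V_i\to\CC^{\delta_i}$. Forgetting $\gamma$ gives $\rho\colon\widehat Z\to Z$. Since $Q$ is symmetric, the canonical bundle of $[\widehat U/G]$ is pulled back from $S$, and transposition shows that $\widehat M^+$ is empty if and only if $\widehat M^-$ is. By Cor.~\ref{cor:GIT} and Thm.~\ref{thm:main},
$$\rho_*h_{\widehat Z}(\widehat M^+)\simeq\rho_*h_{\widehat Z}(\widehat M^-).$$
The left side is $h_Z(M^+_d(A,B))$, because $\widehat M^+$ is a vector bundle over $M_d^+(A,B)$.

For the right side, let $\GG_m$ scale $\gamma$. This action contracts $\widehat Z$ onto its fixed locus $Z$. So all limits as $t\to0$ exist in $\widehat M^-$, and the fixed locus of $\widehat M^-$ is projective over $Z$. At a fixed point, $V$ is a direct sum of weight subrepresentations. The maps $\alpha$ and $\beta$ involve only the weight zero summand $V'$, and $\gamma$ involves only one other summand $V''$. The remaining summands are killed by $(\beta,\gamma)$, so they vanish. Hence the fixed locus is the disjoint union of the varieties $F_e=M^-_{d-e}(A,B)\times N_e$, where $e=\dim V''$.

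The tangent directions of negative weight along $F_e$ are the arrows from $V''$ to $V'$ and the maps $V''_i\to B_i$, modulo $\bigoplus_i\Hom(V_i'',V_i')$. So the attracting cell of $F_e$ has codimension $c_e=b\cdot e-\chi(e,d-e)$. By \cite{BB}, the cells filter $\widehat M^-$ and are affine bundles over the $F_e$, compatibly with the maps to $Z$. The localization triangles express $\rho_*h_{\widehat Z}(\widehat M^-)$ as an iterated extension of the objects $h_Z(F_e)L^{c_e}$. The extensions split by Lem.~\ref{lem:hom}.
\end{proof}

Now choose maps $\sigma_p\colon B_j\to A_i$ for finitely many paths $p\colon i\to j$. They present a module $\sG$ over $\sO_S\otimes\CC Q$, with generators $A$ and relations $B$. The transposed maps present a module $\sK$ over the opposite algebra. Denote by $\Quot_d(\sG)$ the $S$-scheme of quotient modules which are locally free over the base, of dimension vector $d$, and similarly for $\sK$.

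\begin{corollary}\label{cor:quot}
For any choice of the maps $\sigma_p$,
$$h_c(\Quot_d(\sG))\simeq\bigoplus_{0\le e\le d}h_c(\Quot_{d-e}(\sK))\otimes h_c(N_e)\otimes L^{\delta\cdot(d-e)-\chi(e,d-e)}.$$
\end{corollary}

\begin{proof}
Let $V_p\colon V_i\to V_j$ be the action of the path $p$, and take $w=\sum_p\operatorname{tr}(\sigma_p\beta_jV_p\alpha_i)$. The space $M_d^+(A,B)$ is a vector bundle of rank $b\cdot d$ with fibre coordinate $\beta$. With the potential $w$ it is of Cayley type, and the zero locus is given by $\sum_pV_p\alpha_i\sigma_p=0$ for each $j$. This is $\Quot_d(\sG)$. Likewise, $M^-_{d-e}(A,B)\times N_e$ is a vector bundle of rank $a\cdot(d-e)$ with fibre coordinate $\alpha$. Dualizing $V'$ identifies its zero locus with $\Quot_{d-e}(\sK)\times N_e$. Apply $\mathrm F_w$ to Thm.~\ref{thm:flip}, and use Lem.~\ref{lem:cayley} and the identity $a\cdot(d-e)+b\cdot e-b\cdot d=\delta\cdot(d-e)$.
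\end{proof}

If $Q$ has one vertex and no arrows, then $N_j=\Gr_j(\delta)$ and the exponent is $(d-j)(\delta-j)$, in agreement with \cite{J}.

\begin{thebibliography}{GWZ}

\bibitem[Ay1]{Ay1} J. Ayoub, \emph{Les six op\'erations de Grothendieck et le formalisme des cycles \'evanescents dans le monde motivique I, II}, Ast\'erisque 314, 315 (2007).

\bibitem[Ay2]{Ay2} J. Ayoub, \emph{Note sur les op\'erations de Grothendieck et la r\'ealisation de Betti}, J. Inst. Math. Jussieu 9 (2010).

\bibitem[Ay3]{Ay3} J. Ayoub, \emph{La r\'ealisation \'etale et les op\'erations de Grothendieck}, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014).

\bibitem[BFK]{BFK} M. Ballard, D. Favero, L. Katzarkov, \emph{Variation of geometric invariant theory quotients and derived categories}, J. Reine Angew. Math. 746 (2019).

\bibitem[Ba]{Ba} V. Batyrev, \emph{Birational Calabi--Yau $n$-folds have equal Betti numbers}, in New trends in algebraic geometry, Cambridge Univ. Press, 1999.

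\bibitem[BB]{BB} A. Bia\l ynicki-Birula, \emph{Some theorems on actions of algebraic groups}, Ann. of Math. 98 (1973).

\bibitem[CR]{CR} A. Chiodo, Y. Ruan, \emph{LG/CY correspondence: the state space isomorphism}, Adv. Math. 227 (2011).

\bibitem[CD]{CD} D.-C. Cisinski, F. D\'eglise, \emph{Triangulated categories of mixed motives}, Springer, 2019.

\bibitem[CH]{CH} A. Corti, M. Hanamura, \emph{Motivic decomposition and intersection Chow groups I}, Duke Math. J. 103 (2000).

\bibitem[Da]{Da} B. Davison, \emph{The critical CoHA of a quiver with potential}, Q. J. Math. 68 (2017).

\bibitem[EG]{EG} D. Edidin, W. Graham, \emph{Equivariant intersection theory}, Invent. Math. 131 (1998).

\bibitem[FJR]{FJR} H. Fan, T. Jarvis, Y. Ruan, \emph{A mathematical theory of the gauged linear sigma model}, Geom. Topol. 22 (2018).

\bibitem[FK]{FK} D. Favero, T. Kelly, \emph{Proof of a conjecture of Batyrev and Nill}, Amer. J. Math. 139 (2017).

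\bibitem[FW]{FW} B. Fu, C.-L. Wang, \emph{Motivic and quantum invariance under stratified Mukai flops}, J. Differential Geom. 80 (2008).

\bibitem[GWZ]{GWZ} M. Groechenig, D. Wyss, P. Ziegler, \emph{Geometric stabilisation via $p$-adic integration}, J. Amer. Math. Soc. 33 (2020).

\bibitem[HL]{HL} D. Halpern-Leistner, \emph{The derived category of a GIT quotient}, J. Amer. Math. Soc. 28 (2015).

\bibitem[HP]{HP} V. Hoskins, S. Pepin Lehalleur, \emph{Motivic mirror symmetry and $\chi$-independence for Higgs bundles in arbitrary characteristic}, arXiv:2205.15393.

\bibitem[J]{J} Q. Jiang, \emph{On the Chow theory of Quot schemes of locally free quotients}, arXiv preprint, 2020.

\bibitem[JMW]{JMW} D. Juteau, C. Mautner, G. Williamson, \emph{Parity sheaves}, J. Amer. Math. Soc. 27 (2014).

\bibitem[Ki]{Ki} A. King, \emph{Moduli of representations of finite-dimensional algebras}, Quart. J. Math. 45 (1994).

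\bibitem[La]{La} G. Laumon, \emph{Transformation de Fourier homog\`ene}, Bull. Soc. Math. France 131 (2003).

\bibitem[LLW]{LLW} Y.-P. Lee, H.-W. Lin, C.-L. Wang, \emph{Flops, motives, and invariance of quantum rings}, Ann. of Math. 172 (2010).

\bibitem[Lu1]{Lu1} D. Luna, \emph{Slices \'etales}, M\'em. Soc. Math. France 33 (1973).

\bibitem[Lu2]{Lu2} D. Luna, \emph{Adh\'erences d'orbite et invariants}, Invent. Math. 29 (1975).

\bibitem[MTY]{MTY} S. Ma, Y. Tu, S. Yang, \emph{On a conjecture of Orlov}, arXiv:2612.33890.

\bibitem[Or]{Or} D. Orlov, \emph{Derived categories of coherent sheaves and motives}, Russian Math. Surveys 60 (2005).

\bibitem[RZ]{RZ} M. Rampazzo, N. Zhang, \emph{A classification of simple $K$-equivalences by roof type}, arXiv:2612.40882.

\bibitem[SS]{SS} M. Satriano, E. Sundbo, \emph{$K$-equivalence and integral cohomology}, arXiv:2601.22085.

\bibitem[Se]{Se} J.-P. Serre, \emph{Lectures on $N_X(p)$}, CRC Press, 2012.

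\bibitem[VZ]{VZ} A. Vishik, K. Zainoulline, \emph{Motivic splitting lemma}, Doc. Math. 13 (2008).

\bibitem[Wa]{Wa} C.-L. Wang, \emph{$K$-equivalence in birational geometry}, arXiv:math/0204160.

\bibitem[Ya]{Ya} T. Yasuda, \emph{The wild McKay correspondence and $p$-adic measures}, J. Eur. Math. Soc. 19 (2017).

\end{thebibliography}

\end{document}
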